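\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Av}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\title[The optimal decay exponent for bounded damping]{The Optimal Decay Exponent for Bounded Damping on the Two-Torus}
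\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that on any flat two-torus, every nonzero bounded damping $W\ge0$ satisfies $\|(-\Delta-s^2+isW)^{-1}\|=O(|s|(\log|s|)^{-\gamma})$ for all $\gamma<1/4$. If $W$ is bounded below on an open set, a power of $|s|$ is gained. On the standard torus we show that no power gain is universal. For every $\delta>0$ there is a H\"older continuous damping for which the square root of the energy is not $O(t^{-1/2-\delta})$, and a Baire-generic bounded damping has this property for all $\delta$ at once. The exponent $1/2$ of Anantharaman and L\'eautaud is therefore optimal. The upper bounds use a local form of Nazarov's uniqueness theorem. The lower bounds use beams in many rational directions whose profiles oscillate on logarithmically many scales.
\end{abstract}
\maketitle

\section{Introduction and main results}
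\subsection{Background}
Let $X=\R^2/\Gamma$ be a flat two-torus. The standard one is $\T^2$, where $\T=\R/2\pi\Z$. We study
\begin{equation}\label{eq:wave}
 \partial_t^2u-\Delta u+W\partial_tu=0,\qquad
 0\le W\in L^\infty(X),\quad \int_XW>0,
\end{equation}
with energy $E(u,t)=\frac12\int_X(|\nabla u|^2+|\partial_tu|^2)$. Decay for data in $H^2\times H^1$ is governed by the operator
\[
 P_W(s)=-\Delta-s^2+isW:H^2(X)\longrightarrow L^2(X).
\]

The bound $E^{1/2}=O(t^{-1/2})$ holds for all such $W$, by the work of Anantharaman and L\'eautaud \cite{AL} and the observability theorem of Burq and Zworski \cite{BZ}. Whether this rate is optimal is Question (3) in \cite[Section 2C]{AL}, and Kleinhenz \cite{CIRM} asked for quasimodes attaining it. Deng \cite{Deng} recently showed that there are none on $\T^2$: the resolvent is $o(|s|)$ and the decay is $o(t^{-1/2})$. His compactness argument gives no rate and leaves open whether the exponent can be raised.

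To our knowledge, the slowest decay previously established for a bounded damping is $t^{-2/3}$. It occurs for the indicator of a strip, by Nonnenmacher \cite[Appendix B]{AL} and Stahn \cite{Stahn}. The dampings with power-like vanishing in \cite{DK,Sun,AK} give faster decay, while the slower rates of Kleinhenz and Wang \cite{KW} use unbounded damping. The best universal exponent was thus known to lie in $[1/2,2/3]$. We show that it equals $1/2$, and that each individual damping beats $t^{-1/2}$ by a quantitative factor.

\subsection{Notation and the main theorems}
Measures on tori are normalized, $|F|$ is the measure of $F$, and $\norm\cdot$ is the $L^2$ norm. Frequencies lie in $\Gamma^*=\{k:k\cdot\Gamma\subset2\pi\Z\}$. Put $D=-\Delta-s^2$ and
\[
 R_W(s)=\norm{P_W(s)^{-1}}_{L^2\to L^2},\qquad
 \cD_W(t)=\sup\{E(u,t)^{1/2}:\norm{u_0}_{H^2}+\norm{u_1}_{H^1}\le1\},
\]
where $(u_0,u_1)$ are the initial data.

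\begin{theorem}[Quantitative gain]\label{thm:upper}
Let $X$ be any flat two-torus and let $W$ be as in \eqref{eq:wave}.
\begin{enumerate}[label=(\roman*)]
\item For every $0<\gamma<1/4$, as $|s|,t\to\infty$,
\[
 R_W(s)=O\bigl(|s|(\log|s|)^{-\gamma}\bigr),\qquad
 \cD_W(t)=O\bigl(t^{-1/2}(\log t)^{-\gamma/2}\bigr).
\]
\item Suppose that $W$ is bounded below by a positive constant on a nonempty open set, as is the case if $W$ is continuous. Then for some $\delta=\delta(W)>0$,
\[
 R_W(s)=O(|s|^{1-\delta}),\qquad \cD_W(t)=O(t^{-1/(2-\delta)}).
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Optimality of the exponent]\label{thm:lower}
Let $X=\T^2$.
\begin{enumerate}[label=(\roman*)]
\item For every $0<\delta<1/2$ there is a H\"older continuous $W$ as in \eqref{eq:wave} such that
\[
 R_W(s_i)\ge s_i^{1-\delta}\ \text{ for some }s_i\to\infty,\qquad
 \limsup_{t\to\infty}t^{1/2+\delta}\cD_W(t)=\infty.
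\]
There is also an open set whose indicator function has both properties.
\item Give $\{W:0\le W\le1\}$ the $L^1$ metric. All $W$ in a dense $G_\delta$ subset have both properties for every $0<\delta<1/2$. The same is true within the subspace of indicator functions.
\end{enumerate}
\end{theorem}

Thus the gain in Theorem~\ref{thm:upper}(i) cannot be replaced by a power, even one depending on $W$. In Theorem~\ref{thm:upper}(ii), the power cannot be chosen independently of $W$. We do not determine the optimal subpolynomial factor in the first statement. Theorem~\ref{thm:lower} uses the arithmetic of $\Z^2$, and we claim it only for the standard torus.

\subsection{Outline of the proof}
Section~\ref{sec:red} contains two reductions. Section~\ref{sec:freq} shows that a quasimode is, up to a power-small error, a sum of beams in rational directions. Section~\ref{sec:unique} shows that where this sum is small on a set of moderate density, every beam is small. Section~\ref{sec:upper} then obtains a contradiction from a one-dimensional equation. The lattice-point count is that of Zygmund \cite{Zygmund}, also used in \cite{BZ,Deng}. Section~\ref{sec:unique} adapts the method of small shifts of Nazarov \cite[Chapter 3]{Nazarov}; see also \cite{NNS}. Jaye and Sethi \cite{JS} have applied Nazarov's Tur\'an inequality to rough damping under a geometric control condition.

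For the lower bounds we look for a sum of beams $v$ such that $Dv$ is supported where $v$ is very small, and we put the damping there. Section~\ref{sec:random} chooses the directions and a random pattern for which the beams cancel to high order at many places. Section~\ref{sec:profile} uses this pattern on logarithmically many scales, and finds by duality a source supported at those places. Section~\ref{sec:lower} builds the quasimodes and the dampings. The use of many scales was suggested by Wolff's counterexamples to boundary unique continuation \cite{Wolff}, although the construction is different. Section~\ref{sec:decay} derives the statements about energy.

\section{Reduction to quasimodes}\label{sec:red}
For real $s\ne0$ the operator $P_W(s)$ is Fredholm of index zero, and
\begin{equation}\label{eq:diss}
 s\norm{W^{1/2}v}^2=\operatorname{Im}\langle P_W(s)v,v\rangle.
\end{equation}
An element of its kernel is therefore a trigonometric polynomial vanishing on $\{W>0\}$, hence zero. So $P_W(s)$ is invertible. Since $P_W(s)^*=P_W(-s)$, we consider only $s>0$.

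\subsection{Consequences of a large resolvent}
Throughout Sections~\ref{sec:freq}--\ref{sec:upper} we suppose that $s$ is large and
\[
 R_W(s)>s/K^2,\qquad 1\le K^2\le s^{1/100}.
\]
Constants there may depend on $X$ and $W$. Choose $v$ with $\norm v=1$ and $\norm{P_W(s)v}\le K^2/s$. By \eqref{eq:diss}, $\norm{W^{1/2}v}\le K/s$. With $F=\{W\ge s^{-1/2}\}$ and $g=-isW\one_Fv$, it follows that
\begin{equation}\label{eq:qm}
 Dv=g+f,\qquad \norm g\le CK,\qquad \norm f\le2Ks^{-1/4},\qquad
 \norm{\one_Fv}\le Ks^{-3/4}.
\end{equation}
The set $F$ contains a fixed set $F_0=\{W\ge a\}$ of positive measure.

\subsection{A test for lower bounds}
\begin{lemma}\label{lem:test}
If $P_W(s)v=W^{1/2}w+f$, then
$\norm v\le(R_W(s)/s)^{1/2}\norm w+R_W(s)\norm f$.
\end{lemma}
\begin{proof}
Identity \eqref{eq:diss} at $-s$ gives $s\norm{W^{1/2}P_W(-s)^{-1}z}^2\le R_W(s)\norm z^2$. Taking adjoints, the operator $P_W(s)^{-1}W^{1/2}$ has norm at most $(R_W(s)/s)^{1/2}$.
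\end{proof}

\section{Frequency concentration near rational directions}\label{sec:freq}
\subsection{Resonant directions}
Set
\[
 L=s^{1/100},\qquad h=s^{-1/5},\qquad \eta=K/L,\qquad
 \cS=\{k\in\Gamma^*:\bigl||k|^2-s^2\bigr|\le L\}.
\]
Call a unit vector $\omega$ \emph{resonant} if it is orthogonal to a primitive $q\in\Gamma^*$ with $|q|\le L^2$, and $\cS$ has a point within $2L^2$ of $s\omega$. The set $\cR$ of resonant vectors has at most $CL^4$ elements, at mutual distances at least $cL^{-4}$. Let
\[
 \cS_\omega=\cS\cap B(s\omega,s^{1/3}),\qquad
 \cS'=\cS\setminus\bigcup_{\omega\in\cR}\cS_\omega.
\]

\begin{lemma}\label{lem:geom}
Each $\cS_\omega$ lies in $B(s\omega,3L^2)$ and on a line parallel to $q$. Distinct points of $\cS'$ are more than $L^2$ apart, and each nonzero vector is a difference of two of them in at most two ways.
\end{lemma}
\begin{proof}
For $k\in\cS_\omega$ we have $k\cdot\omega=s+O(s^{-1/3})$. The values of $k\cdot\omega$ on $\Gamma^*$ are $cL^{-2}$-separated, so $k\cdot\omega$ is constant on $\cS_\omega$. The square of the other coordinate then varies by at most $2L$. This proves the first assertion.

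Suppose $k,k+\xi\in\cS$ and $\xi\ne0$. Then
\[
 k\cdot\xi/|\xi|=-|\xi|/2+O(L/|\xi|).
\]
If $|\xi|\le L^2$, then $k$ is within $2L^2$ of $s\omega$ for a unit normal $\omega$ to $\xi$, so $k\notin\cS'$. If $|\xi|>L^2$, the square of the coordinate of $k$ normal to $\xi$ is $s^2-|\xi|^2/4+O(L)$. Thus $k$ lies in one of two discs of radius $O(\sqrt L)$, each containing at most one point of $\cS'$.
\end{proof}

Let $v_\omega$ and $v'$ be the parts of $v$ with frequencies in $\cS_\omega$ and $\cS'$, and let $v^r=\sum v_\omega$. By \eqref{eq:qm}, $\norm{v-v^r-v'}\le C\eta$.

\subsection{Local exponential sums}
Let $I=[0,1]^2$ and $\lambda_\omega=hs\omega$. For $c\in\C^{\cR}$, $x\in X$ and a function $w$ on $X$, write
\[
 u_c(z)=\sum_\omega c_\omega e^{i\lambda_\omega\cdot z},\qquad
 \norm w_x^2=\int_I|w(x+hz)|^2\dd z,\qquad
 F_x=\{z\in I:x+hz\in F\}.
\]
The function $v^r$ has at most $CL^6$ frequencies, so the sum of the moduli of its coefficients is at most $CL^3$. With $\mathbf v(x)=(v_\omega(x))_\omega$, Lemma~\ref{lem:geom} gives
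\begin{equation}\label{eq:freeze}
 |v^r(x+hz)-u_{\mathbf v(x)}(z)|\le ChL^5\le L^{-10},\qquad z\in I.
\end{equation}
The same holds for any partial sum over $\omega$.

\begin{lemma}\label{lem:gram}
We have $\int_I|u_c|^2=(1+O(L^{-10}))|c|^2$. For measurable $\Omega\subset I$,
\[
 \int_\Omega|u_c|^2\le C|\Omega|^{1/2}|c|^2.
\]
If $|\Omega|>0$, then $\int_\Omega|u_c|^2\ge\frac12|\Omega||c|^2$ on a subspace of codimension at most $C/|\Omega|$.
\end{lemma}
\begin{proof}
The off-diagonal entries of the first quadratic form are $O(L^4/hs)$, which proves the first assertion.

If $\xi=\omega-\omega'\ne0$, then $\omega+\omega'=\pm(4-|\xi|^2)^{1/2}\xi^\perp/|\xi|$. Changing $\xi$ by $2/hs$ changes the right side by $O((hs)^{-1/2})=o(L^{-4})$. Hence a unit disc contains $\lambda_\omega-\lambda_{\omega'}$ for at most two ordered pairs with $\omega\ne\omega'$. Multiplying $\one_\Omega$ by a fixed smooth cutoff equal to one on $I$ shows that
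\[
 |\widehat{\one_\Omega}(\xi)|^2\le
 C\int|\widehat{\one_\Omega}(\xi')|^2(1+|\xi-\xi'|)^{-3}\dd\xi'.
\]
By Plancherel's theorem, the form $\int_\Omega|u_c|^2-|\Omega||c|^2$ therefore has Hilbert--Schmidt norm at most $C|\Omega|^{1/2}$. Both remaining assertions follow.
\end{proof}

Define Fourier multipliers $T_\omega w(x)=\int_Iw(x+hz)e^{-i\lambda_\omega\cdot z}\dd z$. By duality, Lemma~\ref{lem:gram} gives
\begin{equation}\label{eq:bessel}
 \sum_\omega|T_\omega w(x)|^2\le C\norm w_x^2,\qquad
 \sum_\omega|T_\omega(\one_Fw)(x)|^2\le C|F_x|^{1/2}\norm w_x^2.
\end{equation}

\subsection{Removal of the isolated frequencies}
\begin{lemma}\label{lem:remove}
We have $\norm{v-v^r}\le C\eta$, $\norm{\one_Fv^r}\le C\eta$, and
$\sum_\omega\norm{T_\omega v-v_\omega}^2\le C\eta^2$.
\end{lemma}
\begin{proof}
Fix a small $\eps>0$ and let $G_0=\{x:|(F_0)_x|\ge1-\eps\}$. For $x\in G_0$, Lemma~\ref{lem:gram} and \eqref{eq:freeze} give $2\norm{\one_{F_0^c}v^r}_x^2\le\norm{v^r}_x^2+CL^{-20}$. Hence
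\[
 \norm{v^r+v'}_x^2\le\norm{\one_F(v^r+v')}_x^2+\norm{v^r}_x^2
 +2\norm{\one_{F_0^c}v'}_x^2+CL^{-20}.
\]
Integration over $G_0$ produces the weight $\chi(y)=\int_I\one_{G_0}(y-hz)\dd z$, which satisfies $|\nabla\chi|\le C/h$. All frequencies of $v^r\overline{v'}$ have length at least $s^{1/3}/2$, so
\[
 \Bigl|\int\chi v^r\overline{v'}\Bigr|\le Ch^{-1}s^{-1/3}L^3\le L^{-10}.
\]
We obtain
\[
 \int\chi(1-2\one_{F_0^c})|v'|^2\le C\eta^2.
\]
As $s\to\infty$, the weight on the left tends to $\one_{F_0}$ in $L^2$. By Lemma~\ref{lem:geom}, the function $|v'|^2-\norm{v'}^2$ has $L^2$ norm at most $\sqrt2\norm{v'}^2$, and its frequencies have length greater than $L^2$. The left side is therefore $(|F_0|+o(1))\norm{v'}^2$. So $\norm{v'}\le C\eta$, which gives the first two bounds.

Finally, \eqref{eq:freeze} and Lemma~\ref{lem:gram} show that $(T_\omega v^r(x))_\omega$ differs from $\mathbf v(x)$ by $O(L^{-10}(1+|\mathbf v(x)|))$. Applying \eqref{eq:bessel} to $v-v^r$ gives the third bound.
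\end{proof}

\section{A local uniqueness estimate}\label{sec:unique}
\subsection{Arbitrarily many directions}
Nazarov's quantitative form of Zygmund's uniqueness theorem concerns integer frequencies. We need the following variant.

\begin{lemma}\label{lem:unique}
Fix $0<\sigma<1/2$. Uniformly in $c$ and in measurable $\Omega\subset I$ with $|\Omega|\ge(\log s)^{-\sigma}$,
\[
 |c|^2\le s^{o(1)}\int_\Omega|u_c|^2.
\]
\end{lemma}
\begin{proof}
Write $u=u_c$ and $\theta=(\log s)^{-\sigma}$. Choose an integer $J$ with $2^J\asymp s^2$. Put $n=\lceil C_1/\theta\rceil$, with $C_1$ large, and $\beta=1/(8n+8)$. Call a set \emph{dyadic} if it is a union of dyadic subsquares of $I$ of side $2^{-J}$. We claim that each dyadic $\Omega$ with $\theta/2\le|\Omega|<1-\beta$ lies in a dyadic $\Omega'$ such that
\begin{equation}\label{eq:spread}
 |\Omega'|\ge(1+\beta/2)|\Omega|,\qquad
 \int_{\Omega'}|u|^2\le JC^n\int_\Omega|u|^2.
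\end{equation}

Consider the maximal dyadic squares $Q$ in which $\Omega$ has density at least $1-\beta$. They cover $\Omega$, and none equals $I$. Choose a median side $\tau$, so that those of side at least $\tau$, and those of side at most $\tau$, each have total area at least $|\Omega|/2$. Let $\Omega'$ be the union of $\Omega$ and the parents $\widehat Q$ of the latter squares. Each parent has $\Omega$-density less than $1-\beta$. Considering the maximal parents gives the first inequality in \eqref{eq:spread}.

\emph{A recurrence.} For $|t|_\infty\le\tau/4n$, let $\Omega_t=\bigcap_{k=0}^n(\Omega-kt)$. If $Q$ has side at least $\tau$, then $\Omega_t$ contains at least half of the concentric square $\frac12Q$ of half the side. Thus $|\Omega_t|\ge\theta/32$, and the subspace that Lemma~\ref{lem:gram} gives for $\Omega_t$ has codimension at most $n$. Hence some polynomial $p(z)=\sum_{k=0}^np_kz^k$ with $\sum|p_k|^2=1$ puts $(c_\omega p(e^{i\lambda_\omega\cdot t}))_\omega$ in that subspace. It follows that
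\[
 \sum_\omega|c_\omega p(e^{i\lambda_\omega\cdot t})|^2
 \le\frac2{|\Omega_t|}\int_{\Omega_t}\Bigl|\sum_kp_ku(x+kt)\Bigr|^2\dd x
 \le Cn^2\int_\Omega|u|^2.
\]
For $|z|=|w|=1$ and $\rho\ge0$ we have $|z-\rho w|\ge\frac12(1+\rho)|z-w|$. Also $\max_{|z|=1}|p|\ge1$. Move the roots of $p$ radially to the unit circle, and add roots at $1$ if necessary. This gives a monic $p^*$ of degree $n$, with unimodular roots, such that $|p^*|\le2^n|p|$ on the circle. Consequently $r_t(x)=\sum_kp_k^*u(x+kt)$ satisfies
\begin{equation}\label{eq:rt}
 \int_I|r_t|^2\le C^n\int_\Omega|u|^2.
\end{equation}
We choose $p^*$ measurably in $t$.

\emph{Extension to a parent.} Let $Q$ have side $\ell\le\tau$. For $x\in\widehat Q$ and $y\in\frac12Q$, put $t=(y-x)/8n$. Then $|t|_\infty\le\ell/4n$, and $y+kt\in Q$ for $0\le k<n$. For fixed $x$, the maps $y\mapsto y+kt$ expand area. So for at least half of the points $y$, all these $n$ points lie in $\Omega$.

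The Taylor coefficients of $1/p^*$ of order less than $8n$ are at most $2^{9n}$ in modulus. Multiplying $p^*$ by this Taylor polynomial gives $1+z^{8n}\tilde p(z)$, with $\deg\tilde p<n$. Therefore
\[
 |u(x)|^2\le C^n\Bigl(\sum_{0\le k<n}|u(y+kt)|^2+\sum_{0\le k<8n}|r_t(x+kt)|^2\Bigr).
\]
Average over the good $y$. The first sum contributes at most $C^n|Q|^{-1}\int_{\Omega\cap Q}|u|^2$. The second contributes at most $C^n$ times the average of $\sum_k(\one_I|r_t|^2)(x+kt)$ over $|t|_\infty\le\ell/4n$. Integrate over $x\in\widehat Q$, sum over the squares of side $\ell$, and use \eqref{eq:rt}. There are at most $J$ possible sides, so \eqref{eq:spread} follows.

\emph{Iteration.} After $O(n\log(2/\theta))$ applications of \eqref{eq:spread} we reach a set of measure at least $1-\beta$. The integral of $|u|^2$ over that set is at least $|c|^2/2$, by Lemma~\ref{lem:gram}. The total loss is
\[
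 (JC^n)^{O(n\log(2/\theta))}=\exp O\bigl((\log s)^{2\sigma}\log\log s\bigr)=s^{o(1)}.
\]

For general $\Omega$, let $\Omega^*$ be the union of the squares of side $2^{-J}$ in which $\Omega$ has density at least $\theta/2$. Then $|\Omega^*|\ge\theta/2$. The oscillation of $u$ on such a square is at most $s^{-1/2}|c|$, so
\[
 \int_{\Omega^*}|u|^2\le C\theta^{-1}\int_\Omega|u|^2+Cs^{-1}|c|^2.
\]
Apply the dyadic case to $\Omega^*$ and absorb the last term.
\end{proof}

\subsection{Finitely many directions}
The Tur\'an--Nazarov inequality \cite[Chapter 1]{Nazarov} states that a sum $p$ of $N$ exponentials with real frequencies satisfies $\sup_J|p|\le(C|J|/|H|)^{N-1}\sup_H|p|$ for every interval $J$ and every $H\subset J$ of positive measure. It implies that if $c$ has at most $N$ nonzero entries, then
\begin{equation}\label{eq:turan}
 |c|^2\le(C/|\Omega|)^{2N}\int_\Omega|u_c|^2.
\end{equation}
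Indeed, $|u_c|^2\le2|\Omega|^{-1}\int_\Omega|u_c|^2$ on at least half of $\Omega$. By polar coordinates, some segment in $I$ starting at a maximum point of $|u_c|$ meets this subset in length at least $|\Omega|/C$. Apply the inequality on that segment, and then Lemma~\ref{lem:gram}.

\section{The one-dimensional equation and the upper bounds}\label{sec:upper}
\subsection{An estimate on the circle}
\begin{lemma}\label{lem:1d}
Let $0\le A\le1$ on $\T$ with $\int A\ge\delta>0$, and let $\beta,\Lambda\in\R$. If $u\in H^2(\T)$ solves $((-i\partial+\beta)^2-\Lambda)u=A^{1/2}g+f$, then for $0<\lambda\le1$,
\[
 \norm u\le C_\delta\bigl(\norm f+\lambda\norm g+\lambda^{-4}\norm{A^{1/2}u}\bigr).
\]
\end{lemma}
\begin{proof}
Suppose that $\norm u=1$ and that the bracket is at most a small $\eps$. Multiplying by $e^{i\beta t}$, we may assume that $-u''-\Lambda u=G:=A^{1/2}g+f$, where $u$ is quasiperiodic. Testing with $u$ gives $|\norm{u'}^2-\Lambda|\le2\eps$. Poincar\'e's inequality for $|u|$ gives $1\le C_\delta(\norm{u'}^2+\norm{A^{1/2}u}^2)$. Hence $\Lambda\ge c_\delta>0$.

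Put $e=|u|^2+|u'|^2/\Lambda$, $M=\max e\ge1$ and $\kappa=\eps^{1/2}\lambda^3$. Test the equation with $u\min(1,\kappa/|u|)$. Projection onto a disc is a monotone map, so
\[
 \int_{|u|\le\kappa}|u'|^2\le\kappa(\Lambda+\norm G)\le C\kappa\Lambda/\lambda.
\]
On $\{|u|>\kappa\}$ we use $|u'|^2/\Lambda\le M\kappa^{-2}|u|^2$. Together these bounds yield
\[
 \int Ae\le CM\eps^{1/2}\lambda^2.
\]
Since $e'=-2\Lambda^{-1}\operatorname{Re}(G\overline{u'})$, it follows that
\[
 \int|e'|\le CM^{1/2}\bigl(\eps^{1/4}\lambda\norm g+\norm f\bigr)\le CM\eps.
\]
So $e\ge M/2$ everywhere. Then $\delta M/2\le\int Ae\le CM\eps^{1/2}$, which is impossible for small $\eps$.
\end{proof}

\subsection{Proof of the stationary upper bounds}
Let $\theta=c_0K^{-4}$, with $c_0$ small, and let $G=\{x:|F_x|\ge\theta\}$. Then $|G|\ge|F|-\theta\ge|F_0|/2$. Let $\Pi_\omega$ be the projection onto the frequencies on the line parallel to $q$ that contains $\cS_\omega$. Set $w_\omega=\Pi_\omega T_\omega v$. Lemma~\ref{lem:remove} gives $\sum\norm{w_\omega-v_\omega}^2\le C\eta^2$, so $\sum\norm{w_\omega}^2\ge1/2$. Moreover,
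\[
 Dw_\omega=\Pi_\omega(\one_GT_\omega g)+\Pi_\omega(\one_{G^c}T_\omega g+T_\omega f).
\]

After conjugation by $e^{ik\cdot x}$ with $k\in\cS_\omega$, the operator $\Pi_\omega$ is the conditional expectation given $t=q\cdot x\in\T$. On its range, $D$ takes the form $|q|^2((-i\partial_t+\beta)^2-\Lambda)$. Let $A$ be the conditional expectation of $\one_G$. By Cauchy--Schwarz, the first source term is $A^{1/2}$ times a function of norm at most $\norm{T_\omega g}$.

Apply Lemma~\ref{lem:1d}, square, and sum over $\omega$. Since $g=\one_Fg$, the bounds \eqref{eq:qm} and \eqref{eq:bessel} give
\[
 1\le C\Bigl(\theta^{1/2}K^2+K^2s^{-1/2}+\lambda^2K^2
 +\lambda^{-8}\sum_\omega\norm{\one_Gw_\omega}^2\Bigr).
\]
With $\lambda=c_0^{1/4}/K$ the first three terms are absorbed, and
\begin{equation}\label{eq:key}
 1\le CK^8\Bigl(\eta^2+\int_G|\mathbf v|^2\Bigr).
\end{equation}

For Theorem~\ref{thm:upper}(i), take $K^2=(\log s)^\gamma$ and $2\gamma<\sigma<1/2$. For $x\in G$, Lemma~\ref{lem:unique} and \eqref{eq:freeze} give
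\[
 |\mathbf v(x)|^2\le s^{o(1)}\bigl(\norm{\one_Fv^r}_x^2+L^{-20}\bigr).
\]
By Lemma~\ref{lem:remove}, \eqref{eq:key} becomes $1\le s^{o(1)}L^{-2}$. This is false for large $s$. Hence $R_W(s)\le s(\log s)^{-\gamma}$ for all large $s$.

For (ii), the set $F$ contains a fixed ball. Let $B$ be the concentric ball of half the radius. Lemmas~\ref{lem:gram} and~\ref{lem:remove}, with \eqref{eq:freeze}, give $\int_B|\mathbf v|^2\le C\eta^2$. There is $q_0$ such that, when $|q|\ge q_0$, every closed geodesic orthogonal to $q$ spends a fixed positive proportion of its length in $B$. Since $|v_\omega|$ is constant along these geodesics, the corresponding $\omega$ contribute at most $C\eta^2$ to $\sum\norm{v_\omega}^2$.

At most $N$ directions remain, where $N\ge1$ depends only on $q_0$ and $X$. The sum of their beams has norm at most $C\eta$ on $F$. Using \eqref{eq:turan} for this sum, we get $\int_G|\mathbf v|^2\le CK^{8N}\eta^2$. Now \eqref{eq:key} reads $1\le CK^{8N+10}L^{-2}$. This is false for large $s$ if $K^2=s^\delta$ and $0<\delta<1/(200N+250)$. Both resolvent bounds in Theorem~\ref{thm:upper} are proved.

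\section{Directions and random patterns}\label{sec:random}
In Sections~\ref{sec:random}--\ref{sec:lower} we take $X=\T^2$ and discard the auxiliary notation of Sections~\ref{sec:freq}--\ref{sec:upper}. Fix an integer $m\ge1$. Constants now depend only on $m$.

\subsection{Directions and amplitudes}
Let $r^2$ be a product of $\nu$ distinct primes congruent to $1$ modulo $4$. The circle of radius $r$ contains $4\cdot2^\nu$ lattice points, all primitive. Let $p_1,\dots,p_N$ be all those in a most populated residue class modulo $3$. We take $\nu$ so large that $N\ge d^2$, where $d=2(m+4)^2+1$.

If $i\ne i'$, then $p_i-p_{i'}$ is not parallel to any $p_j$. Otherwise $p_ip_{i'}=-p_j^2$ in $\Z[\sqrt{-1}]$. Each of these points is divisible by exactly one prime from each conjugate pair dividing $r^2$, so the three would be associates. They are invertible modulo $3$, and the four units are distinct modulo $3$, so they would coincide. In particular, no two of the $p_j$ are parallel.

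Arrange $d^2$ of the indices in a square array. Choose real numbers $a_j$, not all zero and vanishing off the array, such that
\begin{equation}\label{eq:moments}
 \sum_{i\in J}a_iH(p_i)=0
\end{equation}
for every row or column $J$ and every polynomial $H$ on $\R^2$ of degree at most $m+3$. This is possible because there are at most $2d(m+4)^2<d^2$ conditions.

Put $\tau_jx=p_j^\perp\cdot x$ and fix a prime $b>4r^2$. If $Q$ is a power of $b$ and $\Z_Q=\Z/Q\Z$, then the maps
\begin{equation}\label{eq:indep}
 (\tau_i,\tau_j)\quad(i\ne j),\qquad (\tau_i-\tau_{i'},\tau_j)\quad(i\ne i')
\end{equation}
are bijections of $\Z_Q^2$, because their determinants are nonzero and smaller than $b$ in modulus.

\subsection{Splines}
Let $I_0=[-\frac12,\frac12]$, and let $B$ be the convolution of five copies of $\one_{I_0}$. This is the quartic B-spline. It is $C^3$, has bounded fourth derivative, is supported in $[-\frac52,\frac52]$, and its integer translates sum to one. For $u=(u_{-2},\dots,u_2)\in\R^5$ set
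\[
 P_u(\sigma)=\sum_{|i|\le2}u_iB(\sigma-i),\qquad\sigma\in I_0.
\]
The map $u\mapsto P_u$ is a rational linear isomorphism onto the polynomials of degree at most four. For each integer $\kappa$ with $|\kappa|<b/2$ there is therefore a rational matrix $\Theta_\kappa$ such that
\begin{equation}\label{eq:subdiv}
 b^2P_u((\kappa+\sigma)/b)=P_{\Theta_\kappa u}(\sigma).
\end{equation}
Let $e_i$ be the standard basis of $\R^5$. Choose positive integers $A_0,A$ such that all the vectors $A_0e_i$ and $A_0\Theta_\kappa e_i$ belong to
\[
 \cA=\{-A,\dots,A\}^5.
\]

\subsection{A random pattern}
The symbol $\Av$ denotes the average over $\Z_Q$ or $\Z_Q^2$. The next lemma says that if $\sum\psi_j\circ\tau_j$ is small wherever a given combination of patterns occurs, then each $\psi_j$ is nearly constant on the occurrences of its own pattern.

\begin{lemma}\label{lem:random}
There are $\eps_0,C>0$ with the following property. Let $\theta>0$ be small, let $Q\ge\theta^{-C}$ be a power of $b$, and let $U\subset\Z_Q$ have density at least $1-\eps_0$. Then there exist
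\begin{itemize}
\item a set $U^*\subset U$ of density at most $C\theta$;
\item integers $c_\iota\in[-A,A]$, $\iota\in\Z_Q$, vanishing off $U^*$ and with sum zero;
\item for each $u\in\cA$, a set $S(u)\subset U^*$ of density at least $\theta^C$ on which $(c_{\iota-2},\dots,c_{\iota+2})=u$,
\end{itemize}
such that the following holds. For any $u^1,\dots,u^N\in\cA$, any sets $T_j\supset S(u^j)$, and any $\psi_j:\Z_Q\to\C$, the means $\mu_j$ of $\psi_j$ over $S(u^j)$ satisfy
\begin{equation}\label{eq:gap}
 \Bigl|\sum_j\mu_j\Bigr|^2+\sum_j\Av\,\one_{T_j}|\psi_j-\mu_j|^2
 \le\theta^{-C}\,\Av_x\prod_j\one_{T_j}(\tau_jx)\Bigl|\sum_j\psi_j(\tau_jx)\Bigr|^2.
\end{equation}
\end{lemma}
\begin{proof}
Independently for each $\iota\in U$, mark $\iota$ with each of the integers in $[-A,A]$ with probability $\theta$, and otherwise leave it unmarked. Let $S(u)$ be the set of $\iota$ such that $\iota+i$ has mark $u_i$ for $|i|\le2$. Let $U'=\{\iota:\iota+\{-2,\dots,2\}\subset U\}$, which has density at least $1-5\eps_0$. The variable $\theta^{-5}\one_{S(u)}(\iota)$ has expectation $\one_{U'}(\iota)$. Such variables are independent at points whose mutual distances exceed $4$.

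For a tuple $(u^j)$, put $\nu_j=\theta^{-5}\one_{S(u^j)}\circ\tau_j$. For $i\ne j$, put
\[
 K=\prod_{l\ne i,j}\nu_l,\qquad K_0=\prod_{l\ne i,j}\one_{U'}\circ\tau_l.
\]
We show that with positive probability at most $C\theta Q$ points are marked, and the following hold for all tuples and indices.
\begin{enumerate}[label=(R\arabic*)]
\item The average of $\prod_{i\ne j}\nu_i$ over each line $\{\tau_j=\iota\}$ is at least $1/2$.
\item As a kernel in the variables $(\tau_ix,\tau_jx)$, the function $K-K_0$ has operator norm at most $\theta^5/8N$ on $L^2(\Z_Q)$, with normalized measure.
\item $\Av\,\nu_i\nu_j(1-K_0)\le(8N)^{-2}$.
\end{enumerate}

By \eqref{eq:indep}, the average in (R1) has expectation at least $1-5N\eps_0-C/Q$. Changing one mark changes it by at most $C\theta^{-5N}/Q$. The bounded differences inequality \cite{McD} bounds the failure probability by $\exp(-cQ\theta^{10N})$, which allows a union bound over all lines.

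The fourth power of the norm in (R2) is at most the average, over all rectangles, of the product of the kernel at the four corners. By \eqref{eq:indep}, for all but a proportion $C/Q$ of rectangles the $4(N-2)$ values of the $\tau_l$ at the corners have mutual distances greater than $4$. For those rectangles the product has expectation zero. So the fourth power of the norm has expectation at most $C\theta^{-20N}/Q$.

The quantity in (R3) has expectation at most $5N\eps_0+C\theta^{-10}/Q$. The number of tuples depends only on $m$. Markov's inequality thus gives (R2), (R3) and the bound on the number of marks, provided $\eps_0$ is small and $Q$ exceeds a large power of $1/\theta$.

Fix such a marking. The lower bound on the density of $S(u)$ follows from (R1). Let $c_\iota$ be the mark of $\iota$ when there is one. Assign $\pm1$ to at most $CA\theta Q$ unmarked points of $U$ so that the total sum is zero, and set $c_\iota=0$ elsewhere. Let $U^*$ consist of the marked points and these extra points.

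To prove \eqref{eq:gap}, put $\varphi_j=(\psi_j-\mu_j)\circ\tau_j$ for $j>1$ and $\varphi_1=(\psi_1+\sum_{j>1}\mu_j)\circ\tau_1$. Write $\norm{\varphi_j}_j^2=\Av\,\nu_j|\varphi_j|^2$. For $i\ne j$, split
\[
 K=1+(K_0-1)+(K-K_0)
\]
in the cross term $\Av\,\nu_i\nu_jK\varphi_i\overline{\varphi_j}$. The first part contributes zero, because $\tau_i$ and $\tau_j$ are independent and one of $\nu_i\varphi_i$, $\nu_j\varphi_j$ has mean zero. Each other part contributes at most $\norm{\varphi_i}_i\norm{\varphi_j}_j/8N$, by (R3) with Cauchy--Schwarz and by (R2). With (R1) for the diagonal terms, we get
\[
 \Av\prod_j\nu_j\Bigl|\sum_j\psi_j\circ\tau_j\Bigr|^2
 \ge\frac14\sum_j\norm{\varphi_j}_j^2.
\]
This gives \eqref{eq:gap} with $S(u^j)$ in place of $T_j$ on the left. For $\iota\in T_j$ and $\tau_jx=\iota$, write
\[
 \psi_j(\iota)-\mu_j=\sum_i\psi_i(\tau_ix)-\sum_i\mu_i-\sum_{i\ne j}(\psi_i(\tau_ix)-\mu_i).
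\]
Square, multiply by $\prod_{i\ne j}\nu_i$, average, and use (R1). This proves \eqref{eq:gap}.
\end{proof}

\section{A multiscale profile}\label{sec:profile}
Let $\Pi_j$ be the orthogonal projection onto functions of $\tau_jx\in\T$. Since $p_j$ is primitive, $\Pi_j$ keeps exactly the frequencies orthogonal to $p_j$.

\begin{proposition}\label{prop:profile}
Let $O\subset\T$ be a finite union of closed arcs with $|O|<\eps_0/2$. Let $n$ be sufficiently large and $h=2\pi b^{-n}$. There is a finite union $Y$ of closed arcs of length at least $h$, with $|Y|\le C/n$, whose distance from $O$ is bounded below independently of $n$. There are also a real $\phi\in C^3(\T)$ supported in $Y$, a number $\Lambda\ge0$, a nonempty closed set $F\subset\bigcap_j\tau_j^{-1}(Y)$, and $g_0\in L^2(\T^2)$ supported in $F$, such that:
\begin{enumerate}[label=(\alph*)]
\item $\norm\phi_{C^2}\le C$, $\norm\phi\ge n^{-C}$, and $\Lambda+\norm{g_0}\le n^C$.
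\item For $x\in F$, the function $V(x,y)=\sum_ja_j\phi(\tau_jx)e^{ip_j\cdot y}$ satisfies
\[
 |V(x,y)|\le C(|y|^m+h^2),\qquad |\nabla_xV(x,y)|\le C(|y|^m+h).
\]
\item $\Pi_jg_0=r^2a_j(-\phi''-\Lambda\phi)\circ\tau_j$ for every $j$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section. We write $x\lesssim y$ for $x\le n^Cy$.

\subsection{The profile and the cancellation set}
Take $\theta=n^{-2}$, and let $n_0$ be the least integer such that $Q=b^{n_0}$ is allowed in Lemma~\ref{lem:random}. Put $\ell_k=2\pi b^{-k}$, so that $\ell_{n_0}\ge n^{-C}$. Fix a finite union of arcs $O'$ that is a neighborhood of $O$ and has measure less than $\eps_0/2$.

For $k=n_0,\dots,n$ in turn, apply Lemma~\ref{lem:random} with $Q=b^k$ and
\[
 U=\{\iota:\dist(\ell_k\iota,\,O'\cup Y_{n_0}\cup\dots\cup Y_{k-1})>3\ell_k\}.
\]
Denote the resulting objects by $U_k^*$, $c_{k,\iota}$ and $S_k(u)$. Define
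\[
 Y_k=\bigcup_{\iota\in U_k^*}\ell_k\bigl[\iota-\tfrac52,\iota+\tfrac52\bigr],\qquad
 \phi_k(t)=\ell_k^2\sum_\iota c_{k,\iota}B(t/\ell_k-\iota).
\]
Each $Y_k$ has measure at most $C\theta$ and consists of arcs longer than $\ell_k$. The complement of $U$ thus has density at most $|O'|+o(1)$ at every step, as the lemma requires. The sets $Y_k$ are disjoint. Put
\[
 Y=\bigcup_kY_k,\qquad \phi=\sum_k\phi_k,\qquad
 \Lambda=\norm{\phi'}^2/\norm\phi^2.
\]
We have $|\phi_k^{(l)}|\le C\ell_k^{2-l}$ for $0\le l\le4$. Also $\norm\phi^2\ge c\ell_{n_0}^5$, because $S_{n_0}(e_0)$ is nonempty. This gives the bounds on $\phi$ and $\Lambda$ in (a).

The arcs $\ell_k(\iota+I_0)$ will be called the \emph{cells of level $k$}. For $u\in\cA$, let $T_k(u)$ be the set of $\iota$ whose cell lies in $Y$ and satisfies
\[
 \phi(\ell_k(\iota+\sigma))=\ell_k^2P_u(\sigma),\qquad\sigma\in I_0.
\]
Then $S_k(u)\subset T_k(u)$. Let $\mathbf T_k(u)$ be the union of these cells, and let $\mathbf T_k=\bigcup_u\mathbf T_k(u)$. The set $\mathbf T_k$ contains the support of $\phi_k$. By \eqref{eq:subdiv}, for $k<n$,
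\begin{equation}\label{eq:link}
 \text{the cells indexed by $S_k(0)$ and by $S_k(A_0e_i)$ lie in }\mathbf T_k\cap\mathbf T_{k+1}.
\end{equation}

Call a tuple $(u^1,\dots,u^N)\in\cA^N$ \emph{admissible at level $k<n$} if
\begin{equation}\label{eq:adm}
 u^i=\one_J(i)\,u+\one_{J'}(i)\,u'
\end{equation}
for a row $J$, a column $J'$, and some $u,u'\in\cA$. At level $n$, every tuple is admissible. Let
\[
 Z=\{z\in\R^2:|\tau_jz|\le\tfrac12\text{ for all }j\}.
\]
Let $F$ be the union of the polygons $\ell_k(x+Z)$, over all levels $k$, all admissible tuples, and all $x\in\Z_{b^k}^2$ with $\tau_jx\in T_k(u^j)$ for every $j$. This set is nonempty by \eqref{eq:gap}, and it lies in $\bigcap\tau_j^{-1}(Y)$.

On a polygon of level $k<n$,
\[
 \ell_k^{-2}V(\ell_k(x+z),y)
 =\sum_{i\in J}a_iP_u(p_i^\perp\cdot z)e^{ip_i\cdot y}
 +\sum_{i\in J'}a_iP_{u'}(p_i^\perp\cdot z)e^{ip_i\cdot y}.
\]
By \eqref{eq:moments}, all $y$-derivatives of order less than $m$ vanish at $y=0$, identically in $z$. On a polygon of level $n$ we have $|V|\le Ch^2$ and $|\nabla_xV|\le Ch$. This proves (b).

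\subsection{The dual estimate}
Put $f=-\phi''-\Lambda\phi$. For $\psi_1,\dots,\psi_N\in L^2(\T)$, let
\[
 \cE=\Bigl\|\one_F\sum_i\psi_i\circ\tau_i\Bigr\|.
\]
We shall prove that for every $j$ in the array,
\begin{equation}\label{eq:dual}
 \Bigl|\int f\psi_j\Bigr|\lesssim\cE.
\end{equation}
The functional $\one_F\sum\psi_i\circ\tau_i\mapsto r^2\sum a_i\int f\psi_i$ is then well defined, with norm at most $n^C$. The Riesz representation theorem gives $g_0$ satisfying (a) and (c).

\emph{Step 1: dependence on the pattern alone.} Let $\Psi^i_{k,u}$ be the $\ell_k$-periodic function obtained by averaging $\psi_i$ over the cells indexed by $S_k(u)$. Fix an admissible tuple. Apply \eqref{eq:gap} to the functions $\iota\mapsto\psi_i(\ell_k(\iota+\tau_iz))$, and integrate over $z\in Z$.

The polygons $\ell_k(x+Z)$ have disjoint interiors, so the right side is $\lesssim\cE^2$. The vectors $p_i$ have equal length and are pairwise nonparallel. Hence each line $\{\tau_iz=\sigma\}$ with $\sigma\in I_0$ meets $Z$ in a segment of length between $c$ and $C$. We obtain
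\begin{equation}\label{eq:step1}
 \int_Z\Bigl|\sum_i\Psi^i_{k,u^i}(\ell_k\tau_iz)\Bigr|^2\dd z\lesssim\cE^2,\qquad
 \norm{\psi_i-\Psi^i_{k,u^i}}_{L^2(\mathbf T_k(u^i))}\lesssim\cE.
\end{equation}

Fix $j$ in the array, and write $\psi=\psi_j$ and $\Psi_{k,u}=\Psi^j_{k,u}$. Let $J$ and $J'$ be the row and column through $j$. The second bound in \eqref{eq:step1} applies with $i=j$ and any $u^j\in\cA$, by taking $u'=0$ in \eqref{eq:adm}.

\emph{Step 2: linearity.} Use the first bound in \eqref{eq:step1} for the four tuples \eqref{eq:adm} given by $(u,u')$, $(u,0)$, $(0,u')$ and $(0,0)$. Since $J\cap J'=\{j\}$, every index other than $j$ cancels in their alternating sum. Thus
\begin{equation}\label{eq:add}
 \norm{\Psi_{k,u+u'}-\Psi_{k,u}-\Psi_{k,u'}+\Psi_{k,0}}\lesssim\cE
 \qquad(u,u',u+u'\in\cA).
\end{equation}
At level $n$ we may also compare two tuples that differ only at $j$. This gives
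\begin{equation}\label{eq:last}
 \norm{\Psi_{n,u}-\Psi_{n,0}}\lesssim\cE.
\end{equation}

Let $P_{k,u}$ be the $\ell_k$-periodic function equal to $\ell_k^2P_u(t/\ell_k)$ on the central cell. Its derivatives are taken inside the cells. The $5\times5$ matrix $(P_{e_i}^{(l)}(\sigma))_{i,l}$ is invertible, uniformly in $\sigma\in I_0$. We may therefore define $\ell_k$-periodic functions $\alpha_{k,0},\dots,\alpha_{k,4}$ by
\[
 \Psi_{k,e_i}-\Psi_{k,0}=\sum_{l=0}^4\alpha_{k,l}P_{k,e_i}^{(l)},\qquad|i|\le2.
\]
Summing \eqref{eq:add} along a lattice path in $\cA$ extends this identity from $e_i$ to every $u\in\cA$, with an error of norm $\lesssim\cE$. Since $\phi=P_{k,u}$ on $\mathbf T_k(u)$, \eqref{eq:step1} gives
\begin{equation}\label{eq:local}
 \Bigl\|\psi-\Psi_{k,0}-\sum_l\alpha_{k,l}\phi^{(l)}\Bigr\|_{L^2(\mathbf T_k)}\lesssim\cE.
\end{equation}

\emph{Step 3: comparison of levels.} Set $\alpha_{n+1,l}=0$ and $\delta_{k,l}=\alpha_{k,l}-\alpha_{k+1,l}$. These differences are $\ell_k$-periodic. We claim that
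\begin{equation}\label{eq:incr}
 \norm{\delta_{k,l}}\lesssim\ell_k^{l-2}\cE,\qquad n_0\le k\le n.
\end{equation}
For $k=n$ this follows from \eqref{eq:last}. For $k<n$, let $u$ be $0$ or $A_0e_i$. By \eqref{eq:link}, we may subtract \eqref{eq:local} at levels $k$ and $k+1$ on the cells indexed by $S_k(u)$. The function
\[
 \Psi_{k,0}-\Psi_{k+1,0}+\sum_l\delta_{k,l}P_{k,u}^{(l)}
\]
therefore has norm $\lesssim\cE$ on these cells. It is $\ell_k$-periodic and the cells have density at least $n^{-C}$, so its norm on $\T$ is $\lesssim\cE$. Subtracting the case $u=0$ and inverting the matrix proves \eqref{eq:incr}.

\emph{Step 4: summation.} Put $f_k=-\phi_k''-\Lambda\phi_k$ and $G_{k,l}=f_k\phi_k^{(l)}$. Since $\sum_\iota c_{k,\iota}=0$, the $\ell_k$-periodization of $\phi_k$ vanishes. Hence $\int f_k\Psi_{k,0}=0$. As $|f_k|\lesssim1$, \eqref{eq:local} gives
\[
 \Bigl|\int f\psi-\sum_{k,l}\int\alpha_{k,l}G_{k,l}\Bigr|\lesssim\cE.
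\]
There are at most $5n$ terms in the sum, and $|G_{k,l}|\lesssim\ell_k^{2-l}$. Also $\alpha_{k,l}=\sum_{k'\ge k}\delta_{k',l}$.

For $l\ge2$, \eqref{eq:incr} gives $\norm{\alpha_{k,l}}\lesssim\ell_k^{l-2}\cE$. These terms are therefore $\lesssim\cE$.

For $l=0,1$ we have $|\partial^{2-l}G_{k,l}|\lesssim1$. The nonzero frequencies of $\delta_{k',l}$ have modulus at least $b^{k'}$. Integrating by parts $2-l$ times, we find
\[
 \Bigl|\int\Bigl(\delta_{k',l}-\int\delta_{k',l}\Bigr)G_{k,l}\Bigr|
 \lesssim\ell_{k'}^{2-l}\norm{\delta_{k',l}}\lesssim\cE.
\]
Only the means $\langle\alpha_{k,l}\rangle$ remain. For $l=1$ they contribute nothing, because $G_{k,1}$ is a derivative. For $l=0$, the choice of $\Lambda$ gives $\sum_k\int G_{k,0}=\int f\phi=0$. Hence
\[
 \sum_k\langle\alpha_{k,0}\rangle\int G_{k,0}
 =\sum_k\langle\alpha_{k,0}-\alpha_{n_0,0}\rangle\int G_{k,0}.
\]
By \eqref{eq:incr}, each term on the right is $\lesssim\ell_k^{-2}\cE\cdot\ell_k^2=\cE$. This proves \eqref{eq:dual} and Proposition~\ref{prop:profile}. \qed

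\section{Quasimodes and the lower bounds}\label{sec:lower}
\subsection{One frequency}
\begin{proposition}\label{prop:one}
Let $O$ be as in Proposition~\ref{prop:profile}, and let $\eps'>0$. There are $s>1/\eps'$, a finite union of closed arcs $Y'\subset\T\setminus O$ with $|Y'|<\eps'$, and a compact set $\Sigma\subset\T^2$ with nonempty interior, having the following properties. The open $s^{-2}$-neighborhood $\Sigma'$ of $\Sigma$ lies in $\bigcap_j\tau_j^{-1}(Y')$. Moreover, whenever
\[
 0\le W\le1,\qquad W\ge\kappa>0\text{ on }\Sigma,\qquad
 W=0\text{ on }\bigcup_j\tau_j^{-1}(Y')\setminus\Sigma',
\]
we have $R_W(s)>\kappa s^{1-5/m}$.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:profile} with $n$ large, and put
\[
 \eps=h^{2/m},\qquad M=\lceil h^{-2}\eps^{-2}\rceil,\qquad s^2=r^2(M^2+\Lambda).
\]
Then $s\asymp M\asymp\eps^{-m-2}$ and $n\asymp\log s$. Let $Y'$ be the closed $2rh$-neighborhood of $Y$, and let
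\[
 \Sigma=\{x:\dist(x,F)\le h,\ \dist(Mx,\tfrac{2\pi}3\Z^2)\le\eps\}.
\]
These sets have the stated geometric properties for large $n$.

\emph{The beams.} Fix a smooth radial $\rho\ge0$ of integral one, supported in the unit disc. A superscript $h$ denotes convolution in $x$ with $h^{-2}\rho(\cdot/h)$. Put $v_0(x)=V^h(x,Mx)$. It is supported in $\bigcup\tau_j^{-1}(Y')$. Since $p_j\cdot p_j^\perp=0$, property (c) gives
\begin{equation}\label{eq:Dv0}
 Dv_0=\sum_je^{iMp_j\cdot x}\,\Pi_jg_0^h.
\end{equation}
One integration by parts in the cross terms shows that
\[
 \norm{v_0}^2=\sum_ja_j^2\norm\phi^2+O(h),
\]
so $\norm{v_0}\ge n^{-C}$.

All the $p_j$ are congruent modulo $3$, so $|V(x,y)|$ is $\frac{2\pi}3\Z^2$-periodic in $y$. Property (b) and Taylor's formula in $x$ give $|v_0|\le Ch^2$ on $\Sigma$. The same bound holds on $\Sigma'$, because $|\nabla v_0|\le Cs$.

\emph{The source.} Define
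\[
 \zeta(y)=\sum_{p\equiv p_1\ (\mathrm{mod}\ 3)}
 \frac{\widehat\rho(\eps p)}{\widehat\rho(\eps p_1)}e^{ip\cdot y},\qquad
 g(x)=g_0^h(x)\zeta(Mx).
\]
By Poisson summation, $\zeta$ is supported within $\eps$ of $\frac{2\pi}3\Z^2$. So $g$ is supported in $\Sigma$. Also $\widehat\zeta(p_j)=1$ for all $j$, and $\sum|\widehat\zeta(p)|\le C\eps^{-2}$. In particular $\norm g\le n^C\eps^{-2}$.

Expand $g$ as the sum of the terms $\widehat\zeta(p)\widehat{g_0^h}(\xi)e^{i(Mp+\xi)\cdot x}$. The terms with $|p|=r$ and $p\cdot\xi=0$ sum to $Dv_0$, by \eqref{eq:Dv0}. Among the other terms, let $g_1$ collect those with $|\xi|\le\sqrt M$, and let $g_2$ collect the rest. Since $h\sqrt M\ge1/\eps$ and $\widehat\rho$ decays rapidly, $\norm{g_2}\le s^{-2}$.

Every term of $g_1$ satisfies
\[
 \bigl||Mp+\xi|^2-s^2\bigr|\ge M.
\]
Indeed, if $|p|\ne r$, the left side is at least $cM^2$. If $|p|=r$, it equals $|2Mp\cdot\xi+|\xi|^2-r^2\Lambda|$. Here $p\cdot\xi$ is a nonzero integer, and both $|\xi|^2$ and $r^2\Lambda$ lie in $[0,M]$. Dividing term by term, as in a normal form argument (compare \cite{Sun,AK}), we find $v_1\in H^2$ with
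\[
 Dv_1=g_1,\qquad \norm{v_1}\le n^C\eps^{-2}/M\le n^Ch^2.
\]

\emph{Conclusion.} The function $v=v_0+v_1$ satisfies $\norm v\ge n^{-C}$ and $Dv=g-g_2$. For $W$ as in the statement, $|v_0|\le Ch^2$ almost everywhere on $\{W>0\}$. Hence $s\norm{W^{1/2}v}\le n^C\eps^{-2}$, and
\[
 P_W(s)v=W^{1/2}w-g_2,\qquad \norm w\le\kappa^{-1/2}n^C\eps^{-2}.
\]
By Lemma~\ref{lem:test}, either $R_W(s)\ge s$ or $R_W(s)\ge\kappa sn^{-C}\eps^4$. Since $\eps^4\asymp s^{-4/(m+2)}$, the proposition follows for large $n$.
\end{proof}

\subsection{Proof of the stationary lower bounds}
For Theorem~\ref{thm:lower}(i), take $m>6/\delta$. Apply Proposition~\ref{prop:one} successively, with $O=Y_1'\cup\dots\cup Y_{i-1}'$ at stage $i$. We may arrange that $|Y_i'|<2^{-i-1}\eps_0$ and $s_i\ge2^i$. The sets $Y_i'$ are disjoint. Consequently $\Sigma_l'$ does not meet $\bigcup_j\tau_j^{-1}(Y_i')$ when $l\ne i$.

Both dampings
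\[
 W=\one_{\bigcup_i\Sigma_i'},\qquad
 W=\sum_is_i^{-1/m}\bigl(1-s_i^2\dist(x,\Sigma_i)\bigr)_+
\]
therefore satisfy the hypotheses of every stage, with $\kappa=s_i^{-1/m}$. So $R_W(s_i)>s_i^{1-6/m}$. The first is the indicator of an open set. The second is H\"older continuous of order $1/(4m)$, because its $i$th term has H\"older norm $O(s_i^{-1/(2m)})$.

For (ii), both spaces are complete. For positive integers $m,k$, let $\mathcal U_{m,k}$ consist of the nonzero $W$ for which there are $s>k$ and $v\in H^2$ with
\[
 \norm{P_W(s)v}<s^{-1+5/m}\norm v.
\]
This set is open, since $\norm{(W-W')v}\le\norm v_\infty\norm{W-W'}_{L^1}^{1/2}$ and $H^2\subset L^\infty$.

It is also dense. Given $W_0$, apply Proposition~\ref{prop:one} with $O=\emptyset$ and $\eps'<1/k$. Change $W_0$ to $1$ on $\Sigma$ and to $0$ on the rest of $\bigcup\tau_j^{-1}(Y')$. The result lies in $\mathcal U_{m,k}$ and is within $N\eps'$ of $W_0$. It is an indicator function if $W_0$ is one. By Baire's theorem, $\bigcap_{m,k}\mathcal U_{m,k}$ is a dense $G_\delta$ set. Its elements satisfy the resolvent lower bound for every $\delta$.

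\section{Resolvent bounds and energy decay}\label{sec:decay}
\subsection{Polynomial rates}
No eigenfunction of $\Delta$ vanishes almost everywhere on $\{W>0\}$. Under this condition \cite[Proposition 2.4]{AL}, which rests on the theorem of Borichev and Tomilov \cite{BT}, states that for $\alpha>0$,
\[
 \cD_W(t)=O(t^{-\alpha})\quad\Longleftrightarrow\quad R_W(s)=O(|s|^{1/\alpha-1}).
\]
This gives the energy bound in Theorem~\ref{thm:upper}(ii). It also shows that $\cD_W(t)=O(t^{-1/2-\delta})$ would force $R_W(s)=O(|s|^{1-2\delta})$ when $0<\delta<1/2$. For the dampings of Section~\ref{sec:lower} this is false, and Theorem~\ref{thm:lower} is proved.

\subsection{The logarithmic gain}
We follow \cite[Section 8]{Deng}, where the lattice plays no role. On $(H^1/\C)\times L^2$, the operator $G_W([u],v)=([v],\Delta u-Wv)$ generates a contraction semigroup $T_W(t)$ and has no spectrum on $i\R$. Also $\cD_W(t)\le C\norm{T_W(t)G_W^{-1}}$. For $|s|\ge1$,
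\begin{equation}\label{eq:gen}
 \norm{(is-G_W)^{-1}}\le C(1+|s|R_W(s)).
\end{equation}

We recall the argument for \eqref{eq:gen}. Put $K=1+|s|R_W(s)$. Taking the real part of $\langle P_W(\pm s)z,z\rangle$ bounds $P_W(\pm s)^{-1}:L^2\to H^1$ by $CK$. By duality the same bound holds from $H^{-1}$ to $L^2$. Suppose $(is-G_W)([u],v)=([f],g)$, where the right side has norm one and $f$ has mean zero. For a suitable representative $u$,
\[
 v=isu-f,\qquad P_W(s)v=\Delta f+isg,\qquad P_W(s)u=g+(is+W)f.
\]
The first two identities give $\norm v+|s|\norm u\le CK$. The third then gives $\norm{\nabla u}^2\le s^2\norm u^2+C|s|\norm u\le CK^2$.

By \eqref{eq:gen} and Section~\ref{sec:upper}, $\norm{(is-G_W)^{-1}}\le M(|s|)$, where
\[
 M(S)=C(2+S)^2(\log(2+S))^{-\gamma}.
\]
This function is continuous and increasing. It has positive increase, since $M(\lambda S)\ge c\lambda M(S)$ for $\lambda,S\ge1$. For a bounded semigroup on a Hilbert space whose generator has no imaginary spectrum, a resolvent bound by such a function implies
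\[
 \norm{T_W(t)G_W^{-1}}=O(1/M^{-1}(t)),
\]
by Rozendaal, Seifert and Stahn \cite[Theorem 3.2]{RSS}. Here $M^{-1}(t)\asymp t^{1/2}(\log t)^{\gamma/2}$. This gives the remaining assertion of Theorem~\ref{thm:upper}.

\end{document}
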